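\documentclass[12pt]{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\qq}{\mathfrak{q}}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\depth}{depth}

\begin{document}

\title[Betti numbers of prime ideals]
{Sharp bounds for the Betti numbers of prime ideals\\ and a conjecture of Sally}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Sally's conjecture that a Noetherian local ring whose prime ideals have a bounded number of generators has dimension at most two. More precisely, in every height below the dimension, Valla's upper bounds for the Betti numbers of perfect ideals are attained by prime ideals in every regular local ring, and are reached by prime ideals in every Noetherian local ring if the multiplicity is allowed to grow by a constant factor.
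\end{abstract}

\maketitle

\section{Introduction}

An old question in local algebra asks which invariants control the minimal number of generators $\nu(I)$ of an ideal $I$ in a Noetherian local ring $R$. In small dimension the ring alone does. By a theorem of Cohen \cite{C}, $\nu(I)$ is bounded on all ideals if and only if $\dim R\leq 1$. By a theorem of Sally \cite{S}, it is bounded on the ideals with $\depth R/I>0$ if and only if $\dim R \leq 2$.

In higher dimension one needs invariants of the ideal. For perfect ideals of height $h$ and multiplicity $e$ in a regular local ring, Elias, Robbiano and Valla \cite{ERV} found the best upper bound for $\nu(I)$. Valla \cite{V} then found the best upper bound $b_i(e,h)$ for each Betti number $\beta_i(R/I)$. Caviglia and Murai \cite{CM} removed the perfection hypothesis by fixing the whole Hilbert--Samuel polynomial. The extremal ideals of \cite{CM} are lex ideals, which are usually very far from being prime.

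Much less is known about prime ideals. Sally's theorem bounds their number of generators when $\dim R\leq 2$. The converse, raised in 1978 in \cite[p.~53]{S}, is known as Sally's question or Sally's conjecture. Macaulay \cite{M} found primes with arbitrarily many generators in a polynomial ring in three variables, and Moh \cite{Mo1,Mo2} found them in $K[[x,y,z]]$ in characteristic zero. Recently Gonz\'alez and Planas-Vilanova \cite[Corollary 7.6]{GP} obtained such primes in all three-dimensional regular local rings containing $\mathbb Q$. For singular rings it has been difficult to find even one non-maximal prime which is not a complete intersection. Shimoda conjectured in 2007 that one exists whenever $\dim R \geq 3$. Goto, O'Carroll and Planas-Vilanova \cite{GOP} proved this for regular rings and for certain complete rings of multiplicity at most three, and they settled a graded version.

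We prove both conjectures, with no hypothesis on the ring.

\begin{theorem}\label{sally}
Let $R$ be a Noetherian local ring. The numbers $\nu(P)$, where $P$ runs over the prime ideals of $R$, are bounded if and only if $\dim R\leq 2$.
\end{theorem}

This follows from our main theorem, which compares the primes of an arbitrary local ring with Valla's extremal ideals. We write $\mult$ for the multiplicity.

\begin{theorem}\label{main}
Let $R$ be a Noetherian local ring of dimension $d \geq 2$. There exists a constant $C$ with the following property. For all integers $1\leq h<d$ and $e\geq 1$, there is a prime ideal $P\subset R$ of height $h$ with $\dim R/P=d-h$ such that
$$\mult(R/P)\leq Ce \quad\mbox{and}\quad \beta_i^R(R/P)\geq b_i(e,h)\ \mbox{ for all } i.$$
\end{theorem}

For $1\leq i\leq h$ the number $b_i(e,h)$ grows like $e^{1-1/h}$. For one-dimensional primes we also prove an upper bound of the same order, so the exponent is exact in every local ring (Corollary \ref{growth}). In a regular ring nothing is lost at all.

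\begin{theorem}\label{regular}
Let $R$ be a regular local ring, $1\leq h<\dim R$ and $e\geq 1$. There exists a perfect prime ideal $P\subset R$ of height $h$ and multiplicity $e$, which remains prime in the completion of $R$, such that $\beta_i^R(R/P)=b_i(e,h)$ for all $i$. Thus $\beta_i^R(R/P)\geq\beta_i^R(R/I)$ for all $i$ and for all perfect ideals $I\subset R$ of height $h$ and multiplicity $e$.
\end{theorem}

Moh's primes are instances of this statement with $h=2$. In power series rings we can also prescribe the Hilbert function, provided the quotient has dimension at least two.

\begin{theorem}\label{hilbert}
Let $K$ be an infinite field and $I \neq 0$ a graded perfect ideal of $S=K[x_1,\dots,x_n]$ with $\dim S/I\geq 2$. There exists a perfect prime ideal $P$ of $A=K[[x_1,\dots,x_n]]$ such that $\gr(A/P)$ is Cohen--Macaulay with the Hilbert function of $S/I$, and $\beta_i^A(A/P)\geq\beta_i^S(S/I')$ for all $i$ and for all graded perfect ideals $I'\subset S$ with the Hilbert function of $I$.
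\end{theorem}

The difficulty in Theorem \ref{main} is that a prime ideal given by explicit equations in a system of parameters need not stay prime in a singular ring. We therefore obtain $P$ by contraction. We map $R$ to a power series ring over a discrete valuation ring $W$, which one may view as a small polydisc around a smooth point of the punctured spectrum. In this polydisc we place $e$ conjugate points so close together that they agree with Valla's monomial scheme to high order. The syzygies of the contracted prime are then detected by Tor modules with coefficients in a long Artinian quotient of $W$, in place of the residue field.

Several ingredients are classical. The use of general points to force many generators goes back to Macaulay's examples. That the smallest monomials form a basis of the functions on general points is well known (see \cite{CS}), and we bring the points together by the usual degeneration to an initial ideal. The polydisc comes from the implicit function theorem and, in positive characteristic, from Gabber's refinement of the Cohen structure theorem. The proof of Theorem \ref{hilbert} starts from Hartshorne's distractions \cite{Ha}.

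We do not determine the best constant $C$ in Theorem \ref{main}, and we do not know whether Theorem \ref{hilbert} holds when $\dim S/I=1$.

The sections are arranged as follows. In Section 2 we recall Valla's bounds. In Section 3 we prove upper bounds over arbitrary local rings and deduce Theorem \ref{sally} from Theorem \ref{main}. Section 4 contains the two tools which handle singular rings. In Section 5 we construct the prime ideals and prove Theorems \ref{regular} and \ref{hilbert}. Theorem \ref{main} is proved in Section 6, and Section 7 gives examples.

\section{Super rev-lex sets and Valla's bounds}

In this section we fix notation. Local rings are Noetherian, $\ell(-)$ denotes length, and $\gr(-)$ is the associated graded ring with respect to the maximal ideal. For a finitely generated module $M$ over a local ring $(R,\mm,k)$, let $\beta_i^R(M)=\dim_k\Tor_i^R(M,k)$. Thus $\nu(I)=\beta_1^R(R/I)$ for a proper ideal $I$.

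Fix positive integers $h$ and $e$, and let $X=X_1,\dots,X_h$ be variables. We order the monomials $X^\alpha$ first by the degree $|\alpha|$ and then lexicographically, with $X_1>\dots>X_h$.

\begin{definition}
Let $E\subset\NN^h$ be the set of exponents of the $e$ smallest monomials, and let $L\subset\ZZ[X]$ be the ideal spanned by the other monomials. For elements $x=x_1,\dots,x_h$ of any ring, $L(x)$ denotes the ideal generated by all $x^\beta$ with $\beta\notin E$. We write $b_i(e,h)$ for the $i$th total Betti number of $K[X]/L(X)$ over $K[X]$, where $K$ is a field.
\end{definition}

The monomials $X^\alpha$ with $\alpha \in E$ form the super rev-lex set of cardinality $e$ in the terminology of \cite{CM}. Throughout Sections 2--6, $r$ is the integer defined by
$$\binom{h+r-1}{h}\leq e<\binom{h+r}{h}.$$
Then $E$ contains all exponents of degree less than $r$ and none of degree greater than $r$. The ideal $L$ is strongly stable and is generated in degrees at most $r+1$.

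\begin{lemma}\label{basic}
With this notation, the following hold.
\begin{itemize}
\item[(i)] $\ZZ[X]/L$ has a graded free resolution $G$ over $\ZZ[X]$ whose differentials have entries in $(X)$. The module $G_i$ has rank $b_i(e,h)$, and its basis elements have degrees at most $r+h$.
\item[(ii)] For $i\geq 1$,
$$b_i(e,h)=\sum_{k=i}^h\binom{k-1}{i-1}\,\#\{\alpha\in E:\alpha_k=\dots=\alpha_h=0\}.$$
In particular $b_i(e,h)$ is nondecreasing in $e$. For fixed $1\leq i\leq h$, the ratio $b_i(e,h)/e^{1-1/h}$ lies between two positive constants.
\item[(iii)] There is $w\in\ZZ_{>0}^h$ such that $w\cdot\beta>w\cdot\alpha$ for all $\alpha\in E$ and $\beta\notin E$. Also $|\beta|\geq|\alpha|$ for such $\alpha$ and $\beta$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $G$ be the Eliahou--Kervaire resolution \cite{EK}. It has integer coefficients and is exact over every field, hence over $\ZZ$. A minimal generator $m$ of $L$ whose last variable is $X_k$ contributes $\binom{k-1}{i-1}$ basis elements of degree $\deg m+i-1$ to $G_i$. This gives (i).

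Since $L$ is strongly stable, the minimal generators with last variable $X_k$ are the monomials $m'X_k^a$, where $m'\notin L$ is a monomial in $X_1,\dots,X_{k-1}$ and $a$ is least with $m'X_k^a\in L$. This gives the formula in (ii). The largest set in the formula is the one with $k=h$. Its cardinality lies between $\binom{h+r-2}{h-1}$ and $\binom{h+r-1}{h-1}$, which gives the order of growth.

For (iii), take $w_j=(r+2)^h+(r+2)^{h-j}$. This weight induces our order on the monomials of degree at most $r+1$, and every monomial of $L$ is a multiple of one in $L$ of such a degree. The last assertion is clear.
\end{proof}

\begin{lemma}\label{subst}
Let $x=x_1,\dots,x_h$ be elements of a ring $A$. Then $A/L(x)$ has a filtration with $e$ factors, each a quotient of $A/(x)$. If $x$ is a regular sequence, then the factors are isomorphic to $A/(x)$, and $G\otimes_{\ZZ[X]}A$ is a free resolution of $A/L(x)$.
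\end{lemma}

\begin{proof}
The module $\ZZ[X]/L$ has a filtration with $e$ factors $\ZZ[X]/(X)$. The modules $\Tor_i^{\ZZ[X]}(\ZZ[X]/(X),A)$ are the Koszul homology of $x$, which vanishes for $i>0$ if $x$ is regular.
\end{proof}

\begin{theorem}[Valla \cite{V}]\label{valla}
If $I\subset K[X]$ is a graded ideal of colength $e$, then $\beta_i(K[X]/I)\leq b_i(e,h)$ for all $i$. The same bounds hold for $\beta_i^R(R/I)$ if $I$ is a perfect ideal of height $h$ and multiplicity $e$ in a regular local ring $R$.
\end{theorem}

A proof of the first statement over any field is given in \cite[Section 4]{CM}. The second follows by extending the residue field, taking an Artinian reduction and passing to the associated graded ring.

\section{Multiplicity, Krull dimension and Betti numbers}

In this section we derive the consequences of Theorem \ref{main}. We first show that Valla's bounds persist over any local ring up to a constant. For the number of generators in Cohen--Macaulay rings, bounds of this order are due to Boraty\'nski, Eisenbud and Rees \cite{BER}.

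\begin{proposition}\label{upper}
Let $R$ be a local ring of dimension $d\geq2$. For each $i$ there is a constant $C_i$ such that
$$\beta_i^R(R/I)\leq C_i\mult(R/I)^{1-1/(d-1)}$$
whenever $R/I$ is Cohen--Macaulay of dimension one.
\end{proposition}

\begin{proof}
We may assume that $R$ is complete with infinite residue field $k$. Write $R$ as a quotient of a regular local ring $Q$ of dimension $n$, and fix a $d$-dimensional complete intersection quotient $R'$ of $Q$ which maps onto $R$. Let $g=\mult(R')$ and $h=d-1$.

Let $M=R/I$ and $e=\mult(M)$. Choose a regular system of parameters $u_1,\dots,u_n$ of $Q$ so general that $\Gamma=R'/(u_1,\dots,u_d)$ has length $g$, and $u_d$ is $M$-regular with $\bar M=M/u_dM$ of length $e$. The associated graded ring of $\bar M$ with respect to $(u_1,\dots,u_h)$ is a graded quotient of $\Gamma[X]$. A composition series of $\Gamma$ induces on it a filtration with $g$ factors, each a graded quotient of $k[X]$ of length at most $e$. The length of Koszul homology does not decrease on passing to the associated graded module or to the sum of the factors of a filtration. By Theorem \ref{valla} and Lemma \ref{basic}(ii),
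$$\sum_j\ell\big(H_j(u_1,\dots,u_h;\bar M)\big)\leq g\sum_jb_j(e,h).$$

Now $\Tor^Q(M,k)$ is the Koszul homology of $u_1,\dots,u_h,u_{d+1},\dots,u_n$ on $\bar M$, and each additional element at most doubles the total length. Hence
$$\sum_j\beta_j^Q(M)\leq 2^{n-d}g\sum_jb_j(e,h).$$
Serre's inequality \cite[Proposition 3.3.2]{A} says that the Poincar\'e series $\mathrm P^R_M(t)$ is coefficientwise at most $\mathrm P^Q_M(t)/\big(1-t(\mathrm P^Q_R(t)-1)\big)$. The denominator does not depend on $I$, so the statement follows from Lemma \ref{basic}(ii).
\end{proof}

Theorem \ref{main} is proved in Section 6, independently of this section. We now use it to prove Theorem \ref{sally}.

\begin{proof}[Proof of Theorem \ref{sally}]
If $\dim R\geq3$, Theorem \ref{main} gives primes of height two with $\nu(P)\geq b_1(e,2)$ for every $e$, and these numbers are unbounded. The converse is Sally's. It also follows from Proposition \ref{upper}: if $\dim R\leq1$ there are only finitely many primes, and if $\dim R=2$ then $\dim R/P=1$ for all but finitely many primes $P$.
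\end{proof}

Applying the same argument to a localization, we obtain Shimoda's conjecture in the following stronger form.

\begin{corollary}
Every Noetherian ring of dimension at least three has non-maximal prime ideals of height two which need arbitrarily many generators. In particular, a local ring whose non-maximal primes are all complete intersections has dimension at most two.
\end{corollary}

Theorem \ref{main} with $h=d-1$, Lemma \ref{basic}(ii) and Proposition \ref{upper} give the exact order of growth.

\begin{corollary}\label{growth}
Let $R$ be a local ring of dimension $d\geq2$ and let $1\leq i<d$. There are constants $C',C''>0$ such that, for all large $e$,
$$C'e^{1-1/(d-1)}\leq\max_P\beta_i^R(R/P)\leq C''e^{1-1/(d-1)},$$
where $P$ runs over the primes with $\dim R/P=1$ and $\mult(R/P)\leq e$.
\end{corollary}

\section{Some tools to study arbitrary local rings}

In this section we map a local ring to a power series ring, and we show how such a map detects Betti numbers. We use the Cohen--Gabber theorem \cite{GO,KS}: \textit{a complete local domain $B$ of characteristic $p>0$ has a coefficient field $k$ and a system of parameters $t_1,\dots,t_d$ such that $\Frac B$ is separable over $\Frac k[[t_1,\dots,t_d]]$.}

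\begin{proposition}\label{disc}
Let $(R,\mm)$ be a local ring of dimension $d\geq2$. There exist a complete discrete valuation ring $W$, a ring homomorphism
$$\varphi:R\longrightarrow W[[y_1,\dots,y_{d-1}]],$$
elements $z,x_1,\dots,x_{d-1}\in\mm$ and an integer $c\geq1$ such that
\begin{itemize}
\item[(i)] $\varphi(z)$ is a nonzero element of the maximal ideal of $W$, and $\varphi(x_j)=\varphi(z)^cy_j$ for all $j$;
\item[(ii)] the ideal $\ker\varphi+(z,x_1,\dots,x_{d-1})$ is $\mm$-primary.
\end{itemize}
\end{proposition}

\begin{proof}
Let $B$ be a $d$-dimensional quotient of the completion of $R$ by a minimal prime, and let $\mm_B$ be its maximal ideal. The image of $R$ in $B$ has dimension $d$, and we may replace $R$ by this image. Then $R\subset B$ is dense, and every system of parameters of $R$ is one of $B$.
\medskip

\textit{Step 1}. We find a system of parameters $z,x_1,\dots,x_{d-1}$ of $R$ and a complete discrete valuation ring $V\subset B$ with uniformizer $z$ such that $B$ is finite over the power series ring $A=V[[x_1,\dots,x_{d-1}]]$ and $\Frac B$ is separable over $\Frac A$.

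If $B$ has characteristic zero, this is the Cohen structure theorem. Indeed, if the residue field has characteristic zero, take any system of parameters and $V=k[[z]]$ for a coefficient field $k$. If it has characteristic $p$, take a system of parameters with $z=p$, and let $V$ be a coefficient ring.

Suppose that $B$ has characteristic $p$, and take $k$ and $t_1,\dots,t_d$ as in the Cohen--Gabber theorem. The partial derivatives of $k[[t]]$ extend to derivations $\partial_1,\dots,\partial_d$ of $\Frac B$. Call a derivation $\partial$ of $\Frac B$ \textit{bounded} if $b\,\partial(B)\subset B$ for some nonzero $b\in B$. In this case $b\,\partial(\mm_B^m)\subset\mm_B^{m-1}$ for all $m$. Since $B$ is finite over $k[[t]]$, the $\partial_i$ are bounded, say with the same $b$. Choose $m$ with $b^d\notin\mm_B^{m-1}$. By density there are $t'_j\in R$ with $t'_j\equiv t_j$ modulo $\mm_B^m$. By prime avoidance, we may change them successively by elements of $\mm^m$ so that they form a system of parameters of $R$. Then
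$$\det\big(b\,\partial_i(t'_j)\big)\equiv b^d\pmod{\mm_B^{m-1}},$$
so the matrix $(\partial_i(t'_j))$ is nonsingular.

Let $\partial$ be a derivation of $\Frac B$ vanishing on $k[[t']]$. It is bounded, as $B$ is finite over $k[[t']]$. The bounded derivation $\partial-\sum_i\partial(t_i)\partial_i$ vanishes on $k[t]$. Hence it vanishes on $k[[t]]$ by Krull's intersection theorem, and on $\Frac B$ by separability. Evaluating it at the $t'_j$ gives $\partial(t_i)=0$ for all $i$, so $\partial=0$. A finite field extension without nonzero derivations is separable. Thus we may take $(z,x_1,\dots,x_{d-1})=(t'_1,\dots,t'_d)$ and $V=k[[z]]$.
\medskip

\textit{Step 2}. Let $\theta\in B$ be a primitive element of $\Frac B$ over $\Frac A$. Its minimal polynomial $f$ lies in $A[T]$ and has nonzero discriminant $\delta \in A$. Only finitely many of the primes $x_{d-1}-z^a$, $a\geq1$, of $A$ divide $\delta$. Treating the variables one at a time, we find $a_j \geq 1$ with $\delta(z^{a_1},\dots,z^{a_{d-1}})\neq0$. Replace each $x_j$ by $x_j-z^{a_j}$. This changes neither $A$ nor the ideal generated by the parameters. The polynomial $f_0\in V[T]$ obtained from $f$ by setting all $x_j=0$ now has simple roots.

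Let $\theta_0$ be a root of $f_0$, and let $W$ be the integral closure of $V$ in $(\Frac V)(\theta_0)$. It is a complete discrete valuation ring. Put $\gamma=f_0'(\theta_0)\neq0$ and choose $c\geq 1$ with $z^c\in\gamma^2W$. The substitution $x_j\mapsto z^cy_j$ is an injection $A\to W[[y]]$. Let $\tilde f$ be the image of $f$. Since $\tilde f\equiv f_0$ modulo $\gamma^2(y)$, the polynomial
$$g(U)=\gamma^{-2}\tilde f(\theta_0+\gamma U)$$
has coefficients in $W[[y]]$ and satisfies $g(0)\equiv0$ and $g'(0)\equiv1$ modulo $(y)$. By Hensel's lemma $g$ has a root in $W[[y]]$, and so has $\tilde f$. The injection of $A$ therefore extends to an injection $\Frac B\to\Frac W[[y]]$. Since $B$ is integral over $A$ and $W[[y]]$ is normal, $B$ is mapped into $W[[y]]$. The restriction to $R$ is the required map $\varphi$.
\end{proof}

The next lemma transfers Betti numbers to $R$. It requires no flatness of the maps to and from $R$.

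\begin{lemma}[Comparison Lemma]\label{compare}
Let $\Lambda$ be a quotient of a discrete valuation ring, and let $a\in\Lambda$ satisfy $a^{r+h}\neq0$. Let $D\to\Lambda$ be a ring homomorphism, and let $J\subset D[X]$ be an ideal such that $D[X]/J$ is flat over $D$ and $J\Lambda[X]=L(X)$. Let $P$ be an ideal of a local ring $R$. Suppose that, for some $m\geq h$, there are ring homomorphisms
$$D[X]\longrightarrow R\longrightarrow\Lambda[[y_1,\dots,y_m]]$$
which send $J$ into $P$ and $P$ into $L(y_1,\dots,y_h)$, and whose composite is the $D$-algebra map $X_j\mapsto ay_j$. Then $\beta_i^R(R/P)\geq b_i(e,h)$ for all $i$.
\end{lemma}

\begin{proof}
Fix $i$. For a ring $A$ with a homomorphism to $\Lambda$ and an ideal $I\subset A$, put $\mathcal T(A,I)=\Tor_i^A(A/I,\Lambda)$. This $\Lambda$-module is functorial for homomorphisms over $\Lambda$ which respect the ideals. We map $\Lambda[X]$ to $\Lambda[[y]]$ by $X_j\mapsto ay_j$, and $\Lambda[[y]]$ to $\Lambda$ by $y_j\mapsto0$. We obtain a commutative square
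$$
\begin{array}{ccc}
\mathcal T(D[X],J)&\longrightarrow&\mathcal T(R,P)\\[2pt]
\downarrow&&\downarrow\\[2pt]
\mathcal T(\Lambda[X],L(X))&\stackrel{\sigma}{\longrightarrow}&\mathcal T\big(\Lambda[[y]],L(y_1,\dots,y_h)\big).
\end{array}
$$
Since $D[X]/J$ is flat over $D$, a free resolution of it over $D[X]$ stays exact under $-\otimes_D\Lambda$. Hence the left vertical map is an isomorphism.

By Lemma \ref{subst}, both modules in the bottom row are computed by $G$. As the differentials of $G$ have entries in $(X)$, both are free over $\Lambda$ on the basis of $G_i$. As $G$ is graded, the map $X_j\mapsto ay_j$ lifts to the map of resolutions which multiplies each basis element of degree $l$ by $a^l$. Thus $\sigma$ is diagonal, with entries $a^l$ where $l\leq r+h$. Its image is a direct sum of $b_i(e,h)$ nonzero cyclic modules over the local ring $\Lambda$, so it needs $b_i(e,h)$ generators.

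By the square, this image is a subquotient of $\mathcal T(R,P)$, which is itself a subquotient of a free $\Lambda$-module of rank $\beta_i^R(R/P)$. Over a discrete valuation ring, passing to a subquotient does not increase the number of generators. The inequality follows.
\end{proof}

\section{Construction}

In this section we deform monomial ideals to prime ideals.

\subsection{Deforming Valla's ideals}\

Let $D=\ZZ[z]$ be a polynomial ring. A ring with a chosen element, also denoted by $z$, is regarded as a $D$-algebra. We write our equations over $D$ so that they make sense in every ring.

Fix a discrete valuation ring $W$ with normalized valuation $v$, and $z\in W$ with $0<v(z)<\infty$. Assume that $e\geq2$ and that $e$ is prime to $v(z)$. Let
$$F=T^e-zT-z\quad\mbox{and}\quad\widetilde O=D[T]/(F),$$
and let $t$ be the class of $T$.

\begin{lemma}\label{points}
The ring $W\otimes_D\widetilde O$ is a local domain. There are $q_1,\dots,q_h\in\widetilde O$ such that the determinant $\Delta\in D$ of the family $(q^\alpha)_{\alpha\in E}$ with respect to the basis $1,t,\dots,t^{e-1}$ has nonzero image in $W$.
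\end{lemma}

\begin{proof}
Extend $v$ to an algebraic closure $\Omega$ of $\Frac W$. A root $\tau$ of $F$ is integral over $W$ and satisfies $\tau^e=z(1+\tau)$. So $v(\tau)>0$, and then $v(\tau)=v(z)/e$. This fraction has denominator $e$, so $F$ is irreducible over $\Frac W$. Hence $W[T]/(F)$ is a domain. It is local because $F\equiv T^e$ modulo $z$.

The derivative of $F$ has constant term $-z \neq 0$, so $F$ is separable and $\Omega\otimes_D\widetilde O\cong\Omega^e$. Choosing $h$ elements of this algebra amounts to choosing $e$ points of $\Omega^h$. The $e$ monomials $X^\alpha$, $\alpha\in E$, are linearly independent functions on $\Omega^h$, so they are independent on some set of $e$ points. Thus $\Delta$, as a polynomial in the coordinates of $q_1,\dots,q_h$, is nonzero over $\Omega$. The image of $D$ in $W$ is infinite, since it contains the powers of $z$. So we can choose the coordinates in $D$.
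\end{proof}

\begin{definition}\label{ideals}
Fix $q_1,\dots,q_h$ as in Lemma \ref{points} and $w$ as in Lemma \ref{basic}(iii), and put $s=z\Delta$. For integers $c\geq0$ and $N\geq1$, let
$$\xi_j=z^cs^{(N+1)w_j}q_j\in\widetilde O\qquad(j=1,\dots,h).$$
Let $J_{c,N}\subset D[X]$ be the kernel of the map $X_j\mapsto\xi_j$, and let $O_{c,N}\subset\widetilde O$ be its image.
\end{definition}

\begin{proposition}\label{lift}
Let $J=J_{c,N}$ and $O=O_{c,N}$. Then
\begin{itemize}
\item[(i)] $O$ is a free $D$-module with basis $(\xi^\alpha)_{\alpha\in E}$;
\item[(ii)] $J+(s^N)=L(X)+(s^N)$, and in particular $J+(z)=L(X)+(z)$;
\item[(iii)] $O[1/s]=\widetilde O[1/s]$, and the $\xi^\alpha$ with $\alpha\in E$ are linearly independent over $W$ in $W\otimes_D\widetilde O$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $\beta\notin E$. By Cramer's rule, $\Delta q^\beta=\sum_{\alpha\in E}d_{\beta\alpha}q^\alpha$ with $d_{\beta\alpha}\in D$. Therefore
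$$g_\beta=X^\beta-\sum_{\alpha\in E}d_{\beta\alpha}\,z^{c(|\beta|-|\alpha|)}\,\frac{s^{(N+1)w\cdot(\beta-\alpha)}}{\Delta}\,X^\alpha$$
vanishes at $\xi$. By Lemma \ref{basic}(iii), all coefficients in the sum belong to $s^ND$. So $g_\beta\in J$, and the $\xi^\alpha$ with $\alpha\in E$ span $O$. Their determinant is $\Delta$ times powers of $z$ and $s$. It is a unit in $D[1/s]$ and is nonzero in $W$. This proves (i) and (iii). By (i), the $g_\beta$ span $J$ over $D$, which proves (ii).
\end{proof}

In a regular ring these ideals are already prime.

\begin{proof}[Proof of Theorem \ref{regular}]
Let $x_1,\dots,x_h,z,u_1,\dots,u_l$ be a regular system of parameters of $R$, where $l\geq0$. If $e=1$, take $P=(x)$. Suppose $e\geq2$. Apply the construction to $W=R/(x,u)$, in which $v(z)=1$. Let $J=J_{0,N}$ and $O=O_{0,N}$ with $N>r+1$. Map $D[X]$ to $R$ by $X_j\mapsto x_j$, and put $P=JR$. By faithful flatness, we may assume that $R$ is complete.

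Let $H$ be a free resolution of $O$ over $D[X]$. By Proposition \ref{lift}, $H/zH$ is a free resolution of $\ZZ[X]/L$. By Lemma \ref{subst}, the complex $H\otimes_{D[X]}R/(z)$ has no homology in positive degrees. The long exact sequence for multiplication by $z$ on $H\otimes_{D[X]}R$ shows that $z$ is regular on $R/P$. Since $P+(z)=L(x)+(z)$, Lemma \ref{subst} gives
$$\beta_i^R(R/P)=\beta_i^{R/(z)}\big(R/(L(x)+(z))\big)=b_i(e,h).$$
The same lemma shows that $u$ is a regular sequence on $R/(P+(z))$ and that $\ell(R/(P+(z,u)))=e$. So $P$ is perfect of height $h$. Since $N>r+1$, each minimal generator $X^\beta$ of $L$ is the initial form of the image of $g_\beta$ in $R$. Hence $(z,u)$ is a reduction of the maximal ideal of $R/P$, and $\mult(R/P)=e$.

It remains to show that $P$ is prime. A local ring is a domain if its quotient by a regular sequence is one. So it is enough to consider the one-dimensional Cohen--Macaulay ring $\bar R=R/(P+(u))$. Let $\qq$ be a minimal prime of $\bar R$. If $s\in\qq$, then all $x_j$ lie in $\qq$ by Proposition \ref{lift}(ii), and $\bar R/\qq$ is a quotient of the Artinian ring $W/(s)$. This is impossible, so $s \notin \qq$.

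By Proposition \ref{lift}(iii), the map $O\to\bar R/\qq$ extends to a map $\widetilde O\to\Frac(\bar R/\qq)$. Thus $F$ has a root $\tau$ in the normalization of $\bar R/\qq$. This normalization is a discrete valuation ring, finite over $\bar R/\qq$. Let $v'$ be its normalized valuation. From $\tau^e=z(1+\tau)$ we get
$$\ell\big(\bar R/(\qq+(z))\big)\geq v'(z)=e\,v'(\tau)\geq e.$$
On the other hand, the associativity formula gives
$$e=\ell(\bar R/(z))=\sum_{\qq}\ell(\bar R_\qq)\,\ell\big(\bar R/(\qq+(z))\big).$$
Hence there is only one minimal prime $\qq$, and $\bar R_\qq$ is a field. Since $\bar R$ has no embedded primes, it is a domain.
\end{proof}

\subsection{Deforming arbitrary monomial ideals}\

With two parameters in place of one, every monomial ideal of finite colength can be deformed to a prime. This subsection is not used in the proof of Theorem \ref{main}.

\begin{proposition}\label{monomial}
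Let $K$ be an infinite field and $M\subset K[X]$ a proper monomial ideal of finite colength $e$. There is a prime ideal $P\subset A=K[[X,z,u]]$ such that $z,u$ is a regular sequence on both $A/P$ and $\gr(A/P)$, and both rings become $K[X]/M$ modulo $(z,u)$.
\end{proposition}

\begin{proof}
Let $B=K[[z,u]]$, and let $\Gamma \subset \NN^h$ be the set of exponents of the monomials outside $M$. Choose general linear forms $a_{j,i}$ in $z,u$ for $1\leq j\leq h$ and $0\leq i<e$. For $\alpha\in\Gamma$, put
$$a_\alpha=(a_{1,\alpha_1},\dots,a_{h,\alpha_h})\in B^h\quad\mbox{and}\quad\lambda_\alpha=\sum_ja_{j,\alpha_j}.$$

\textit{Step 1}. We describe the algebra of the points $a_\alpha$. If $\beta\in\Gamma$ or $X^\beta$ is a minimal generator of $M$, let
$$f_\beta=\prod_{j=1}^h\prod_{i<\beta_j}(X_j-a_{j,i}).$$
Then $f_\beta-X^\beta$ is a combination of proper divisors of $X^\beta$, and $f_\beta(a_\alpha)=0$ unless $\alpha\geq\beta$ in each coordinate. Let $O$ be the quotient of $B[X]$ by the $f_\beta$ which belong to the minimal generators of $M$. It is spanned by the $X^\alpha$ with $\alpha\in\Gamma$, and evaluation at the points $a_\alpha$ maps it to $B^\Gamma$. The matrix $(f_\beta(a_\alpha))_{\alpha,\beta\in\Gamma}$ is triangular. Up to sign, its determinant is the product of the $\lambda_\alpha-\lambda_{\alpha'}$ over the pairs $\{\alpha,\alpha'\} \subset \Gamma$ which differ in exactly one coordinate. In particular, $O$ is free over $B$ on the $X^\alpha$.

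Let $\Phi=\prod_{\alpha\in\Gamma}(T-\lambda_\alpha)$, and map $B[T]/(\Phi)$ to $O$ by $T\mapsto\sum_jX_j$. By comparison with the Vandermonde determinant, the determinant $\delta$ of this map is, up to sign, the product of the $\lambda_\alpha-\lambda_{\alpha'}$ over the pairs which differ in at least two coordinates. Thus $O[1/\delta]=B[1/\delta][T]/(\Phi)$. Choose $q_j\in B[1/\delta][T]$ representing $X_j$. Let $\Gamma^+$ be the union of $\Gamma$ and its translates by the unit vectors, and choose $N>e$ such that $\delta^Nq^\beta\in B[T]$ for all $\beta\in\Gamma^+$.
\medskip

\textit{Step 2}. By generality, the forms $a_{j,i}-a_{j,i-1}$ are pairwise nonproportional and none of them divides $z\delta$. Let $\Pi$ be their product. We claim that
$$\Phi'=\Phi+\Pi\,(z\delta)^N$$
is irreducible over $\Frac B$.

Otherwise $\Phi'=\Phi_1\Phi_2$ with $\Phi_1,\Phi_2\in B[T]$ monic of positive degree. The initial form of $\Phi'$ in $K[[z,u,T]]$ is $\Phi$. So there is a partition $\Gamma=\Gamma_1\sqcup\Gamma_2$ with $\#\Gamma_k=\deg\Phi_k$ such that $\Phi_k$ has initial form $\prod_{\alpha\in\Gamma_k}(T-\lambda_\alpha)$. Every element of $\Gamma$ is joined to $0$ by unit steps inside $\Gamma$. Hence some $\alpha\in\Gamma_1$ and $\alpha'\in\Gamma_2$ differ by a unit vector, and $\pi=\lambda_\alpha-\lambda_{\alpha'}$ is a factor of $\Pi$.

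Modulo $\pi$, each $\Phi_k$ is a monic divisor of $\Phi$. It is therefore homogeneous, and equal to the reduction of its initial form. Since $\lambda_\alpha\equiv\lambda_{\alpha'}$ modulo $\pi$, both $\Phi_1(\lambda_\alpha)$ and $\Phi_2(\lambda_\alpha)$ are divisible by $\pi$. Then $\pi^2$ divides $\Phi'(\lambda_\alpha)=\Pi(z\delta)^N$, a contradiction.
\medskip

\textit{Step 3}. Let $O'$ be the $B$-subalgebra generated by the $q_j$ in the field $(\Frac B)[T]/(\Phi')$. For $\beta\in\Gamma^+$, let $\rho_\beta$ and $\rho'_\beta$ be the coefficient vectors of the remainders of $q^\beta$ on division by $\Phi$ and $\Phi'$. By the choice of $N$, we have $\rho'_\beta-\rho_\beta\in z^NB^e$. Let $U$ and $U'$ be the matrices with columns $\rho_\alpha$ and $\rho'_\alpha$, where $\alpha\in\Gamma$.

The matrix $U^{-1}$ expresses the powers of $T$ in the basis of $O$, so it has entries in $B$. Also $U^{-1}\rho_\beta\in B^e$ is the coordinate vector of $X^\beta$ in $O$. It follows that $U^{-1}U'$ has entries in $B$ and is the identity modulo $z^N$. Hence
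$$(U')^{-1}\rho'_\beta=(U^{-1}U')^{-1}U^{-1}\rho'_\beta\in U^{-1}\rho_\beta+z^NB^e.$$
Therefore $O'$ is free over $B$ on the $q^\alpha$ with $\alpha\in\Gamma$. Moreover, for each minimal generator $X^\beta$ of $M$, the kernel of $B[X]\to O'$ contains a polynomial congruent to $f_\beta$ modulo $z^N$. Comparing dimensions, we get $O'/(z,u)=K[X]/M$. So $O'$ is a complete Cohen--Macaulay local domain of the form $A/P$.

These $f_\beta$ are homogeneous of degree at most $e<N$. Thus $\gr(A/P)$ is a quotient of the ring they define in $K[X,z,u]$. By Step 1, that ring is free over $K[z,u]$ on the $X^\alpha$, so it is Cohen--Macaulay of dimension two and multiplicity $e$. In particular $(z,u)$ is a reduction of the maximal ideal of $A/P$, and $\mult(A/P)=e$. The kernel of the surjection onto $\gr(A/P)$ then has dimension less than two, so it is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{hilbert}]
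Let $h$ be the height of $I$. Modulo $n-h$ general linear forms, all the ideals $I'$ in the statement become ideals of finite colength in $K[X]$ with one and the same Hilbert function, and their Betti numbers do not change. Let $M$ be the lex ideal with this Hilbert function. By the Bigatti--Hulett--Pardue theorem \cite{B,H,P}, it has the largest Betti numbers among all graded ideals with this Hilbert function. Apply Proposition \ref{monomial} to $M$ and adjoin $n-h-2$ further variables.
\end{proof}

\section{Proof of the main theorem}

In this section we prove Theorem \ref{main}. Fix $W$, $\varphi$, $z,x_1,\dots,x_{d-1}$ and $c$ as in Proposition \ref{disc}. We also write $z$ for $\varphi(z)\in W$, so that $\varphi$ is a map of $D$-algebras. Let $v$ be the normalized valuation of $W$, and put
$$\lambda=\ell\big(R/(\ker\varphi+(z,x_1,\dots,x_{d-1}))\big)\quad\mbox{and}\quad C=(1+v(z))\lambda.$$

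For any $e\geq1$ there is an integer $e'$ prime to $v(z)$ with $e<e'\leq e+v(z)$, and $b_i(e',h)\geq b_i(e,h)$ by Lemma \ref{basic}(ii). So it is enough to treat the case when $e\geq2$ is prime to $v(z)$, and to prove in this case the bound $\mult(R/P)\leq\lambda e$. We use the construction of Subsection 5.1 for $W$, with a fixed integer $N>c(r+h)$.

By Lemma \ref{points}, $W'=W\otimes_D\widetilde O$ is a local domain. It is complete, being finite over $W$. Let
$$\eta_j=s^{(N+1)w_j}q_j\ \ (j\leq h)\quad\mbox{and}\quad\eta_j=0\ \ (h<j<d).$$
These elements of $\widetilde O$ map into the maximal ideal of $W'$. For $0\leq k<d$, let
$$\psi_k:W[[y_1,\dots,y_{d-1}]]\longrightarrow W'[[y_{k+1},\dots,y_{d-1}]]$$
be the substitution $y_j\mapsto\eta_j$ for $j\leq k$. Its target is a domain, so
$$P_k=\ker(\psi_k\circ\varphi)$$
is a prime ideal of $R$. We show that $P=P_h$ has the required properties.

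\begin{lemma}
The ideal $P$ has height $h$, and $\dim R/P=d-h$.
\end{lemma}

\begin{proof}
Let $1 \leq k <d$. Since $\psi_k$ factors through $\psi_{k-1}$, we have $P_{k-1}\subset P_k$. Let $\chi$ be a monic polynomial over $D$ which vanishes at $z^c\eta_k\in\widetilde O$. Then $\chi(x_k)\in P_k$. Its image under $\psi_{k-1}\circ\varphi$ is the polynomial $\chi(z^cy_k)$ in $y_k$, whose leading coefficient is a power of $z$. So $\chi(x_k)\notin P_{k-1}$. Finally $z\notin P_{d-1}$. Thus
$$P_0\subsetneq P_1\subsetneq\dots\subsetneq P_{d-1}\subsetneq\mm$$
is a chain of length $d=\dim R$, and both statements follow.
\end{proof}

Map $D[X]$ to $R$ by $X_j\mapsto x_j$.

\begin{lemma}\label{sandwich}
One has $J_{c,N}R\subset P$ and $\varphi(P)\subset L(y_1,\dots,y_h)+(s^N)$.
\end{lemma}

\begin{proof}
For $j\leq h$ we have $\psi_h(\varphi(x_j))=z^c\eta_j$, which is the element $\xi_j$ in the definition of $J_{c,N}$. This gives the first inclusion.

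Let $J'\subset W[[y]]$ be the ideal generated by the image of $J_{0,N}$ under $X_j\mapsto y_j$. Then $J'\subset\ker\psi_h$. Put $A=W[[y_{h+1},\dots,y_{d-1}]]$. By Proposition \ref{lift}(ii), the monomials $y^\alpha$ with $\alpha\in E$ generate the $A$-module $W[[y]]/J'$ modulo $z$. Since $A$ and this module are $z$-adically complete, they generate the module. By Proposition \ref{lift}(iii), their images $\eta^\alpha$ under $\psi_h$ are linearly independent over $W$, hence over $A$. Therefore $\ker\psi_h=J'$. The second inclusion now follows from Proposition \ref{lift}(ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We first bound the multiplicity. By Lemma \ref{sandwich} and Proposition \ref{lift}(ii), the ideal $P+(z)$ contains $L(x_1,\dots,x_h)$. It also contains $\ker\varphi$. Applying Lemma \ref{subst} to the ring $R/(\ker\varphi+(z,x_{h+1},\dots,x_{d-1}))$, we get
$$\ell\big(R/(P+(z,x_{h+1},\dots,x_{d-1}))\big)\leq\lambda e.$$
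So the $d-h$ elements $z,x_{h+1},\dots,x_{d-1}$ form a system of parameters of $R/P$. The multiplicity of a local ring is at most the colength of any parameter ideal. Hence $\mult(R/P)\leq\lambda e$.

Now let $\Lambda=W/(s^N)$, $a=z^c$ and $J=J_{c,N}$. Since $v(s)\geq v(z)$ and $N>c(r+h)$, we have $a^{r+h}\neq0$ in $\Lambda$. By Proposition \ref{lift}, $D[X]/J$ is free over $D$ and $J\Lambda[X]=L(X)$. Reducing $\varphi$ modulo $s^N$, we obtain maps
$$D[X]\longrightarrow R\longrightarrow\Lambda[[y_1,\dots,y_{d-1}]]$$
whose composite is $X_j\mapsto ay_j$. By Lemma \ref{sandwich}, they send $J$ into $P$ and $P$ into $L(y_1,\dots,y_h)$. Lemma \ref{compare} gives $\beta_i^R(R/P)\geq b_i(e,h)$ for all $i$.
\end{proof}

\section{Examples}

In this section $K$ is a field of characteristic zero, $r\geq2$ and $e=\binom{r+1}2$. For $h=2$ we then have $L=(X_1,X_2)^r$. Here one may replace $F$ by $T^e-z$, and all choices can be made explicit.

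\begin{example}\label{ex1}
This example is in the spirit of Moh's curves. For $N\geq1$, let $P$ be the kernel of the map $K[[x_1,x_2,z]]\to K[[t]]$ given by
$$z\mapsto t^e,\qquad x_1\mapsto t^{Ne}(1+t),\qquad x_2\mapsto t^{Ne}(1+t)^r.$$
The $e$ integers $i+rj$ with $i+j<r$ are distinct. So the matrix of binomial coefficients $\binom{i+rj}{k}$, where $0\leq k<e$, is nonsingular by Vandermonde's formula. Thus the powers $(1+t)^{i+rj}$ form a basis of $K[[t]]$ over $K[[z]]$. As in Proposition \ref{lift}, it follows that
$$P+(z^N)=(x_1,x_2)^r+(z^N).$$
Since $z$ is regular modulo $P$, the ideal $P$ needs exactly $r+1$ generators. For $r=3$ and $N=1$, a linear change of coordinates gives the branch $(t^6,\,t^7,\,3t^8+t^9)$, whose ideal needs four generators.
\end{example}

\begin{example}
Let $R=K[[x_1,x_2,z,u]]/(u^m-z^m-x_1^m-x_2^m)$ with $m\geq2$. In Proposition \ref{disc} we can take $W=K[[z]]$, $c=1$ and
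$$\varphi(x_1)=zy_1,\qquad\varphi(x_2)=zy_2,\qquad\varphi(u)=z(1+y_1^m+y_2^m)^{1/m}.$$
Let $N>r$, and let $P\subset R$ be the kernel of $\varphi$ followed by the substitution
$$z\mapsto t^e,\qquad y_1\mapsto t^{Ne}(1+t),\qquad y_2\mapsto t^{Ne}(1+t)^r.$$
Put $\Lambda=K[[z]]/(z^N)$. By Example \ref{ex1}, $\varphi(P)\subset(y_1,y_2)^r+(z^N)$. Taking the coefficients of the monomials of degree $r$ in $y_1,y_2$ therefore gives a $\Lambda$-linear map
$$P\otimes_R\Lambda\longrightarrow\Lambda^{r+1}.$$
By the same example, $P$ contains an element congruent to $x_1^ix_2^{r-i}$ modulo $z^N$ for each $i$. So the image contains $(z^r\Lambda)^{r+1}$, and $\nu(P)\geq r+1$. These $r+1$ elements map to zero if $\Lambda$ is replaced by the residue field, which explains the choice of coefficients in Lemma \ref{compare}.
\end{example}

\begin{thebibliography}{GOP}

\bibitem[A]{A}
L. L. Avramov, Infinite free resolutions, in: \textit{Six Lectures on Commutative Algebra}, Progr. Math. \textbf{166}, Birkh\"auser, 1998, 1--118.

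\bibitem[B]{B}
A. M. Bigatti, Upper bounds for the Betti numbers of a given Hilbert function, \textit{Comm. Algebra} \textbf{21} (1993), 2317--2334.

\bibitem[BER]{BER}
M. Boraty\'nski, D. Eisenbud and D. Rees, On the number of generators of ideals in local Cohen--Macaulay rings, \textit{J. Algebra} \textbf{57} (1979), 77--81.

\bibitem[CM]{CM}
G. Caviglia and S. Murai, Sharp upper bounds of the Betti numbers for a given Hilbert polynomial, arXiv:1010.0457.

\bibitem[C]{C}
I. S. Cohen, Commutative rings with restricted minimum condition, \textit{Duke Math. J.} \textbf{17} (1950), 27--42.

\bibitem[CS]{CS}
A. Conca and J. Sidman, Generic initial ideals of points and curves, \textit{J. Symbolic Comput.} \textbf{40} (2005), 1023--1038.

\bibitem[EK]{EK}
S. Eliahou and M. Kervaire, Minimal resolutions of some monomial ideals, \textit{J. Algebra} \textbf{129} (1990), 1--25.

\bibitem[ERV]{ERV}
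J. Elias, L. Robbiano and G. Valla, Number of generators of ideals, \textit{Nagoya Math. J.} \textbf{123} (1991), 39--76.

\bibitem[GO]{GO}
O. Gabber and F. Orgogozo, Sur la $p$-dimension des corps, \textit{Invent. Math.} \textbf{174} (2008), 47--80.

\bibitem[GP]{GP}
L. Gonz\'alez and F. Planas-Vilanova, Explicit minimal generating sets of a family of prime ideals with unbounded minimal number of generators in a three-dimensional power series ring, arXiv:2604.00638.

\bibitem[GOP]{GOP}
S. Goto, L. O'Carroll and F. Planas-Vilanova, Sally's question and a conjecture of Shimoda, \textit{Nagoya Math. J.} \textbf{211} (2013), 137--161.

\bibitem[Ha]{Ha}
R. Hartshorne, Connectedness of the Hilbert scheme, \textit{Publ. Math. IH\'ES} \textbf{29} (1966), 5--48.

\bibitem[H]{H}
H. Hulett, Maximum Betti numbers of homogeneous ideals with a given Hilbert function, \textit{Comm. Algebra} \textbf{21} (1993), 2335--2350.

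\bibitem[KS]{KS}
K. Kurano and K. Shimomoto, An elementary proof of Cohen--Gabber theorem in the equal characteristic $p>0$ case, \textit{Tohoku Math. J.} \textbf{70} (2018), 377--389.

\bibitem[M]{M}
F. S. Macaulay, \textit{The Algebraic Theory of Modular Systems}, Cambridge University Press, 1916.

\bibitem[Mo1]{Mo1}
T. T. Moh, On the unboundedness of generators of prime ideals in power series rings of three variables, \textit{J. Math. Soc. Japan} \textbf{26} (1974), 722--734.

\bibitem[Mo2]{Mo2}
T. T. Moh, On generators of ideals, \textit{Proc. Amer. Math. Soc.} \textbf{77} (1979), 309--312.

\bibitem[P]{P}
K. Pardue, Deformation classes of graded modules and maximal Betti numbers, \textit{Illinois J. Math.} \textbf{40} (1996), 564--585.

\bibitem[S]{S}
J. D. Sally, \textit{Numbers of Generators of Ideals in Local Rings}, Marcel Dekker, 1978.

\bibitem[V]{V}
G. Valla, On the Betti numbers of perfect ideals, \textit{Compositio Math.} \textbf{91} (1994), 305--319.

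\end{thebibliography}

\end{document}
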